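\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}

\title[Hartshorne's conjecture in codimension two]{A quartic degree bound for Hartshorne's conjecture in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex subvariety of $\mathbb{P}^{m+2}$ of dimension $m\ge4$ is a complete intersection if its degree is at most $m^4/256$, or if it lies on a hypersurface of degree at most $m^2/16$. For large $m$ the bounds improve to $m^4/16$ and $m^2/4$. The classical bounds of Holme--Schneider and Ran have order $m^2$ and $m$. We also show that a nef vector bundle of rank two on $\mathbb{P}^n$, $n\ge4$, splits if $c_1\le n^2/8$. The proofs work in every characteristic for subcanonical varieties.
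\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two closely related objects on projective space: \emph{smooth subvarieties of codimension two} and \emph{vector bundles of rank two}. Hartshorne \cite{Har74} conjectured that a smooth complex subvariety of $\bP^n$ of dimension greater than $\frac{2n}{3}$ is a complete intersection. In codimension two, this is equivalent to the splitting of every rank two bundle on $\bP^n$ for $n\ge7$. The conjecture is open, but it is known for varieties whose degree is small compared with their dimension. In codimension two this goes back to Barth and Van de Ven \cite{BV}. In arbitrary codimension, \cite{BEL} treats varieties defined by equations of small degree, and Fedorov \cite{Fed} has recently settled the case where the degree is less than the dimension.

Let $X\subseteq\bP^{m+2}$ be a smooth variety of dimension $m$. It is called \emph{subcanonical} if $\omega_X\cong\cO_X(q)$ for some integer $q$. Over $\bC$ this is automatic for $m\ge4$, by the Barth--Larsen theorem \cite{Lar}. The standard criteria in codimension two are the following.

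\begin{thm}[\cite{Ran,BC,HS}] \label{thm:known}
Let $X\subseteq\bP^{m+2}_\bC$ be a smooth variety of dimension $m\ge4$, with $\omega_X\cong\cO_X(q)$. Then $X$ is a complete intersection if it lies on a hypersurface of degree at most $m$, or if $\deg X<(m+1)(m+7)$, or if $q\le m+3$.
\end{thm}

These bounds have been refined (see e.g. \cite{Hol,EF,EFG}), but as far as we know their orders of growth in $m$ have not changed since the 1980s. Our main results double the exponent in each of them. Both hold over an algebraically closed field of any characteristic.

\begin{thm} \label{thm:main}
Let $X\subseteq\bP^{m+2}$ be a smooth variety of dimension $m\ge4$, with $\omega_X\cong\cO_X(q)$. Then $X$ is a complete intersection in each of the following cases:
\begin{enumerate}
\item $X$ lies on a hypersurface of degree at most $m^2/16$;
\item $\deg X\le m^4/256$;
\item $q+m+1\le m^2/8$.
\end{enumerate}
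\end{thm}

\begin{thm} \label{thm:large}
There is an absolute constant $m_0$ with the following property. If $m\ge m_0$, or if $(q+m+3)^2\ge4\deg X$, then the three bounds in Theorem \ref{thm:main} can be replaced by $m^2/4$, $m^4/16$ and $m^2/2$.
\end{thm}

Thus a smooth complex variety of codimension two and degree $d$ is a complete intersection once its dimension is at least $4d^{1/4}$, whereas Theorem \ref{thm:known} requires dimension about $d^{1/2}$. All three bounds of Theorem \ref{thm:main} are stronger than those of Theorem \ref{thm:known} for $m\ge20$. We do not prove Hartshorne's conjecture itself, which places no restriction on the degree.

For vector bundles we obtain the following splitting criterion. The bundle is not required to have a section with smooth zero locus.

\begin{thm} \label{thm:bundle}
Let $G$ be a nef vector bundle of rank two on $\bP^n$, $n\ge4$. If $c_1(G)\le n^2/8$ or $c_2(G)\le n^4/256$, then $G$ is a direct sum of line bundles. If $n\ge m_0$ or $c_1(G)^2\ge4c_2(G)$, these bounds can be replaced by $n^2/2$ and $n^4/16$.
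\end{thm}

The main difficulty lies with unstable bundles whose Chern classes are those of a split bundle. No condition on the Chern classes of $G$ and its twists can tell these apart from split bundles. We deal with them through the following inequality.

\begin{thm} \label{thm:key}
Let $G$ be a rank two bundle on $\bP^n$ with $c_1(G)=\alpha+\beta$ and $c_2(G)=\alpha\beta$, where $\alpha\le\beta$ are real. Let $V\subseteq\bP^n$ be a subvariety of dimension $m\ge1$. Assume the following:
\begin{enumerate}
\item $G|_V$ is nef;
\item for some integer $\ell>\beta$, there is a section of $G(-\ell)$ on $\bP^n$ that does not vanish identically on $V$.
\end{enumerate}
Then $(m-j)(\ell-\beta+j)\le\alpha$ for every integer $j$ with $0\le j\le m-1$.
\end{thm}

The proof combines two estimates, each of which is only linear in $m$. The first is the case $j=0$: on a variety of dimension $w$ where $G$ is nef, a nonzero section of $G(-\ell)$ can exist only if $\ell\le\beta+\alpha/w$. The second says that $\ell$ can be increased by $j$ if we pass to a suitable cone of codimension at most $j$. This is a version of Ran's argument \cite{Ran} with multisecant lines through a point, and it is related to the use of jumping lines in \cite{BV}. Ran considers secants of $X$ through a general point of $\bP^n$. We instead take secants of the zero scheme of the destabilizing section, and we place the vertex on $V$. We then stop halfway, when the cone still meets $V$ in dimension about $m/2$, and apply the first estimate to the intersection. The two linear gains multiply.

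When $c_1^2<4c_2$, we follow \cite{BC,HS} and compare the positivity of Segre classes with Schwarzenberger's integrality conditions \cite{Sch}. An estimate for binomial coefficients gives the constants in Theorem \ref{thm:main}, and the bound of Burgess type in \cite{Pol} gives those in Theorem \ref{thm:large}.

The paper is arranged as follows. Section \ref{sec:prelim} recalls the facts about rank two bundles that we need. Theorem \ref{thm:key} is proved in Section \ref{sec:cones}, and bundles with $c_1^2<4c_2$ are treated in Section \ref{sec:nonreal}. In Section \ref{sec:proofs} we deduce Theorems \ref{thm:main}, \ref{thm:large} and \ref{thm:bundle}.

\section{Preliminary} \label{sec:prelim}

\subsection{Notation and conventions}

The ground field is algebraically closed, of any characteristic. Varieties are integral and projective. We write $H$ for the hyperplane class of $\bP^n$ and for its pullbacks. Projective bundles parametrize quotients of rank one. A vector bundle $G$ is \emph{nef} if $\cO_{\bP(G)}(1)$ is nef. Globally generated bundles are nef, and so are pullbacks of nef bundles. A bundle \emph{splits} if it is a direct sum of line bundles.

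\subsection{Bundles of rank two}

We regard Chern classes on $\bP^n$ as integers.

\begin{defn}
Let $G$ be a rank two bundle on $\bP^n$, $n\ge2$, with Chern classes $c_1,c_2$.
\begin{enumerate}
\item We put $P_G(t)=t^2-c_1t+c_2$, so that $P_G(k)=c_2(G(-k))$ for $k\in\bZ$. The complex roots $\alpha,\beta$ of $P_G$ are the \emph{Chern roots} of $G$, and $\Delta(G)=c_1^2-4c_2$ is its \emph{discriminant}.
\item We let $\ell(G)$ be the largest integer $k$ with $H^0(\bP^n,G(-k))\neq0$, and put $\tau(G)=c_1-\ell(G)$.
\end{enumerate}
\end{defn}

Twisting $G$ by $\cO(1)$ increases $\alpha$, $\beta$, $\ell(G)$ and $\tau(G)$ by one and preserves $\Delta(G)$. The bundle $G$ is slope semistable if and only if $2\ell(G)\le c_1$.

We use two restriction theorems, valid in every characteristic. By Horrocks \cite{Hor}, a bundle on $\bP^n$ splits if its restriction to some plane splits. By Maruyama \cite{Mar}, a slope semistable bundle of rank less than $n$ on $\bP^n$ remains slope semistable on a general hyperplane. They have the following standard consequence.

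\begin{lem} \label{lem:section}
Let $G$ be a rank two bundle on $\bP^n$, $n\ge2$, that does not split, and let $\ell=\ell(G)$.
\begin{enumerate}
\item The zero scheme of any nonzero section of $G(-\ell)$ is nonempty, of pure codimension two and of degree $P_G(\ell)$. In particular $P_G(\ell)>0$.
\item If the Chern roots $\alpha\le\beta$ are real, then $\ell>\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\ell$ is maximal, the section does not vanish on a divisor. If it had no zeros, then $G$ would be an extension of line bundles on $\bP^n$ and would split. So its zero scheme has pure codimension two and represents $c_2(G(-\ell))$. This proves (1).

As $P_G(\ell)>0$, for (2) it suffices to show that $2\ell>c_1$. Suppose instead that $G$ is semistable. After twisting we may assume that $c_1\in\{0,-1\}$, and then $\Delta(G)\ge0$ gives $c_2\le0$. The restriction of $G$ to a general plane $\Pi$ is semistable, so $H^2(\Pi,G|_\Pi)=0$ by Serre duality. Riemann--Roch gives $\chi(G|_\Pi)=2+c_1-c_2>0$, hence $G|_\Pi$ has a nonzero section. By semistability, $c_1=0$ and the section does not vanish on a curve. Its zero scheme has length $c_2\le0$ and is therefore empty. Thus $G|_\Pi$ is trivial and $G$ splits, a contradiction.
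\end{proof}

\subsection{The Serre construction} \label{sec:serre}

Let $X\subseteq\bP^{m+2}$ be a smooth variety of dimension $m\ge1$ and degree $d$, with $\omega_X\cong\cO_X(q)$. Its normal bundle $N$ has determinant $\cO_X(v)$, where $v=q+m+3$. By the Serre construction (see \cite[Section 1]{Har78}), $X$ is the zero scheme of a section of a rank two bundle $E$ with $c_1(E)=v$ and $c_2(E)=d$. There is an exact sequence
\begin{equation} \label{eq:serre}
0\to\cO_{\bP^{m+2}}\to E\to\cI_X(v)\to0,
\end{equation}
and $E|_X\cong N$. If $E$ splits, then $X$ is a complete intersection.

Since $X$ is smooth, $N(-1)$ is a quotient of the globally generated bundle $T_{\bP^{m+2}}(-1)|_X$. Hence $E(-1)|_X$ is nef. In particular $v\ge2$.

\section{Sections along cones} \label{sec:cones}

In this section we prove Theorem \ref{thm:key}. Throughout, $G$ is a rank two bundle on $\bP^n$, $n\ge2$, with Chern roots $\alpha,\beta$. For $i\ge0$ put
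\[h_i=\alpha^i+\alpha^{i-1}\beta+\cdots+\beta^i,\]
and put $h_{-1}=0$. These are integers, and
\begin{equation} \label{eq:recursion}
h_i=c_1h_{i-1}-c_2h_{i-2}\qquad(i\ge1).
\end{equation}
We begin with the constraint that nefness puts on sections.

\begin{lem} \label{lem:nef}
Let $W$ be a variety of dimension $w\ge1$, and let $f:W\to\bP^n$ be a morphism that is generically finite onto its image. Assume that $f^*G$ is nef.
\begin{enumerate}
\item We have $h_i\ge0$ for $0\le i\le w$.
\item If $H^0(W,f^*G(-k))\neq0$, then $kh_{i-1}\le h_i$ for $1\le i\le w$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi$ be the tautological class on the variety $\bP(f^*G)$, which has dimension $w+1$. Put $x_i=(\xi^{i+1}\cdot H^{w-i})$ for $-1\le i\le w$. Then $x_{-1}=0$ and $x_0=(H^w)_W>0$. The relation $\xi^2=c_1\xi H-c_2H^2$ shows that the $x_i$ satisfy the recursion \eqref{eq:recursion}. Hence $x_i=h_ix_0$.

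Both $\xi$ and $H$ are nef, and a product of nef classes has nonnegative degree on every effective cycle \cite{Kle}. This gives (1). A nonzero section of $f^*G(-k)$ defines an effective Cartier divisor of class $\xi-kH$ on $\bP(f^*G)$. Intersecting it with $\xi^iH^{w-i}$ gives $x_i-kx_{i-1}\ge0$, which is (2).
\end{proof}

Next we produce sections of more negative twists. Fix a point $x\in\bP^n$, and let $\Lambda\cong\bP^{n-1}$ be the space of lines through $x$. The blowup of $\bP^n$ at $x$ is the projectivization of a rank two bundle on $\Lambda$, and the exceptional divisor is a section. For a variety $Q$ with a finite morphism $Q\to\Lambda$, not necessarily surjective, we put
\[Y_Q=\mathrm{Bl}_x\bP^n\times_\Lambda Q.\]
This is a variety of dimension $\dim Q+1$. Let $S_Q\subseteq Y_Q$ be the pullback of the exceptional section, and let $f_Q:Y_Q\to\bP^n$ be the natural map. Then $f_Q^{-1}(x)=S_Q$, and $f_Q$ is finite over $\bP^n\setminus\{x\}$. In particular $\cO(H)$ is trivial on $S_Q$, and $(H^{\dim Y_Q})>0$.

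\begin{lem} \label{lem:cone}
Assume that $\dim Q\ge1$ and $P_G(k)\neq0$. Let $\sigma$ be a section of $f_Q^*G(-k)$ with no zeros on $S_Q$. Then there are a variety $Q'$ with $\dim Q'\ge\dim Q-1$, a finite morphism $Q'\to Q$, and a section of $f_{Q'}^*G(-k-1)$ with no zeros on $S_{Q'}$.
\end{lem}

\begin{proof}
We have
\[\big(c_2(f_Q^*G(-k))\cdot H^{\dim Y_Q-2}\big)=P_G(k)\,(H^{\dim Y_Q})\neq0,\]
so $\sigma$ vanishes somewhere. Let $Q'$ be an irreducible component of its zero locus, with the reduced structure. The zero locus is locally defined by two equations, so $\dim Q'\ge\dim Y_Q-2=\dim Q-1$. Since $Q'$ is disjoint from $S_Q$, it contains no fiber of $Y_Q\to Q$. Hence $Q'\to Q$ is finite.

The inclusion $Q'\subseteq Y_Q$ defines a section $D$ of the $\bP^1$-bundle $Y_{Q'}=Y_Q\times_QQ'\to Q'$. It is an effective Cartier divisor disjoint from $S_{Q'}$. The line bundle $\cO(D-H)$ has degree zero on the fibers, so it is pulled back from $Q'$. It is also trivial on the section $S_{Q'}$. Therefore $\cO(D)\cong\cO(H)$.

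The pullback of $\sigma$ to $Y_{Q'}$ restricts on $D\cong Q'$ to $\sigma|_{Q'}=0$. Dividing it by the equation of $D$, we obtain a section of
\[f_{Q'}^*G(-k)\otimes\cO(-D)\cong f_{Q'}^*G(-k-1).\]
This section has no zeros on $S_{Q'}$, because the pullback of $\sigma$ has none there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Choose a point $x\in V$ at which the given section of $G(-\ell)$ is nonzero. Its pullback to $Y_\Lambda$ has no zeros on $S_\Lambda$. Since $\ell>\beta$, we have $P_G(k)>0$ for all $k\ge\ell$. We apply Lemma \ref{lem:cone} $j$ times, with $k=\ell,\dots,\ell+j-1$. This is allowed, because before each step the base has dimension at least $n-j\ge1$. We obtain a variety $Q$, finite over $\Lambda$ and of dimension at least $n-1-j$, and a section $\sigma'$ of $f_Q^*G(-\ell-j)$ with no zeros on $S_Q$.

The cone $C=f_Q(Y_Q)$ has dimension at least $n-j$ and contains $x$. Let $W_0$ be an irreducible component of $C\cap V$ through $x$. Then $\dim W_0\ge m-j\ge1$. Let $W$ be an irreducible component of $f_Q^{-1}(W_0)$ that maps onto $W_0$, with the reduced structure. It is not contained in $S_Q$, so $W\to W_0$ is generically finite. It meets $S_Q$, because $x\in W_0$. Hence $\sigma'|_W\neq0$. The pullback of $G$ to $W$ is nef, because $W_0\subseteq V$. Lemma \ref{lem:nef} now gives
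\begin{equation} \label{eq:key}
(\ell+j)h_{i-1}\le h_i\qquad(1\le i\le m-j).
\end{equation}

For $i=1$ this reads $\ell+j\le\alpha+\beta$, so $\alpha\ge\ell-\beta>0$. As $\beta\ge\alpha>0$, we have $h_{i-1}\ge i\alpha^{i-1}>0$. Substituting $h_i=\beta h_{i-1}+\alpha^i$ in \eqref{eq:key}, we get
\[\ell+j-\beta\le\frac{\alpha^i}{h_{i-1}}\le\frac{\alpha}{i}.\]
The case $i=m-j$ is the required inequality.
\end{proof}

\begin{cor} \label{cor:real}
Let $G$ be a rank two bundle on $\bP^n$ that does not split, with real Chern roots $\alpha\le\beta$. Let $V$ be a subvariety of dimension $m\ge3$ such that $G|_V$ is nef. Assume that some section of $G(-\ell(G))$ does not vanish identically on $V$. Then
\[\alpha>\tau(G)>\frac{m^2}{4}.\]
\end{cor}

\begin{proof}
By Lemma \ref{lem:section}, the number $u=\ell(G)-\beta$ is positive. We have $\tau(G)=\alpha-u<\alpha$. Theorem \ref{thm:key} with $j=\lfloor m/2\rfloor$ gives
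\[\tau(G)\ge j(m-j)+(m-j-1)u>j(m-j)=\lfloor m^2/4\rfloor.\]
Since $\tau(G)$ is an integer, the result follows.
\end{proof}

\section{Bundles with negative discriminant} \label{sec:nonreal}

In this section $G$ is a rank two bundle on $\bP^n$, $n\ge2$, with $\Delta=\Delta(G)<0$. We write its Chern roots as $\alpha=\rho+y\sqrt{-1}$ and $\bar\alpha$, with $y>0$. Thus
\[\Delta=-4y^2,\qquad P_G(t)=(t-\rho)^2+y^2.\]
We first put Schwarzenberger's conditions in a convenient form.

\begin{lem} \label{lem:divisibility}
For all integers $a$ and $j$ with $1\le j\le n-1$, the number $(j!)^2$ divides
\[\Delta\cdot P_G(a)P_G(a+1)\cdots P_G(a+j-1).\]
\end{lem}

\begin{proof}
By Riemann--Roch on a linear subspace $\bP^i\subseteq\bP^n$,
\[\binom{\alpha}{i}+\binom{\bar\alpha}{i}=\chi\big(G(-i)|_{\bP^i}\big)\in\bZ\qquad(0\le i\le n).\]
Hence $g(\alpha)+g(\bar\alpha)\in\bZ$ for every integer-valued polynomial $g$ of degree at most $n$. Let $g(t)=\binom{t-a}{j}$. Applying this to $g(t)$ and to $tg(t)$, we see that
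\[A=g(\alpha)+g(\b\alpha)\quad\text{and}\quad B=\alpha g(\alpha)+\bar\alpha g(\bar\alpha)\]
are integers. So $(\alpha-\bar\alpha)g(\alpha)=B-\bar\alpha A$ is an algebraic integer in $\bQ(\alpha)$. Its norm is $|\Delta|\,P_G(a)\cdots P_G(a+j-1)/(j!)^2$, which is therefore an integer.
\end{proof}

For the second part of the next lemma we use the following consequence of \cite[Theorem 1.1]{Pol}. If $M$ is sufficiently large, then for every nonprincipal Dirichlet character $\chi$ modulo $M$ there is a prime $p\le M^{1/3}$ with $\chi(p)\notin\{0,1\}$.

\begin{lem} \label{lem:imaginary}
We have $y>n/5$. Moreover, there is an absolute constant $m_0$ such that $y\ge n$ whenever $n\ge m_0$.
\end{lem}

\begin{proof}
Suppose that $y\le n/5$. Put $j=n-1$, and choose $j$ consecutive integers whose average is within $\frac12$ of $\rho$. The average of $(t-\rho)^2$ over these integers is at most
\[\frac{j^2-1}{12}+\frac14\le\frac{n^2}{12}.\]
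So the average of the positive numbers $P_G(t)$ is at most $(\frac1{12}+\frac1{25})n^2=\frac{37}{300}n^2$. By Lemma \ref{lem:divisibility} and the inequality of arithmetic and geometric means,
\[((n-1)!)^2\le\frac{4n^2}{25}\left(\frac{37n^2}{300}\right)^{n-1}.\]
On the other hand, $n!\ge\sqrt{2\pi n}\,(n/e)^n$ gives
\[((n-1)!)^2\ge\frac{2\pi n}{e^2}\left(\frac{n^2}{e^2}\right)^{n-1}.\]
As $300/(37e^2)>1.09$, we obtain $1.09^{n-1}\le\frac{2e^2}{25\pi}n<0.19n$. But $e^t\ge et$ for all real $t$, so $1.09^{n-1}\ge\frac{e\log1.09}{1.09}n>0.21n$. This contradiction proves the first assertion.

Since $\Delta<0$ and $\Delta\equiv0,1\pmod4$, the Kronecker symbol $\chi=(\frac{\Delta}{\cdot})$ is a nonprincipal character modulo $|\Delta|$. By the first assertion, $|\Delta|>4n^2/25$. So if $n$ exceeds an absolute constant, there is a prime $p\le|\Delta|^{1/3}$ with $\chi(p)=-1$. Then $p\nmid\Delta$, and $P_G$ has no root modulo $p$. If $p\le n-1$, this contradicts Lemma \ref{lem:divisibility} with $j=p$. Hence $4y^2=|\Delta|\ge n^3$, which gives $y\ge n$ for $n\ge4$.
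\end{proof}

Nefness forces $\rho$ to be much larger than $y$. The bound on the argument of $\alpha$ in the next proof is Schneider's inequality (see \cite{HS}).

\begin{lem} \label{lem:angle}
Let $V\subseteq\bP^n$ be a subvariety of dimension $m\ge4$ such that $G|_V$ is nef. Then $\rho\ge my/\pi$. If moreover $H^0(V,G(-k)|_V)\neq0$, then
\[c_1-k\ge\frac{(m^2-1)y}{\pi m}.\]
\end{lem}

\begin{proof}
Let $r=|\alpha|$, and let $\theta\in(0,\pi)$ be the argument of $\alpha$. Then
\[h_i=r^i\,\frac{\sin((i+1)\theta)}{\sin\theta}.\]
These numbers are nonnegative for $i\le m$, by Lemma \ref{lem:nef}(1). The first positive multiple of $\theta$ that exceeds $\pi$ is less than $2\pi$, so its sine is negative. It follows that $\theta\le\theta_0:=\pi/(m+1)$. Since $2(m+1)\ge10>\pi^2$, we get
\[\frac{\rho}{y}=\cot\theta\ge\cot\theta_0\ge\frac{\cos\theta_0}{\theta_0}\ge\frac1{\theta_0}-\frac{\theta_0}{2}\ge\frac m\pi.\]

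Now assume that $G(-k)|_V$ has a nonzero section. We have $h_{m-1}>0$, because $m\theta<\pi$. By Lemma \ref{lem:nef}(2) and \eqref{eq:recursion},
\[c_1-k\ge c_1-\frac{h_m}{h_{m-1}}=\frac{c_2h_{m-2}}{h_{m-1}}=r\,\frac{\sin((m-1)\theta)}{\sin(m\theta)}\ge\frac{m-1}{m}\,r.\]
The last step holds because $\frac{\sin t}{t}$ is decreasing on $(0,\pi)$. To conclude, note that $r=y/\sin\theta\ge(m+1)y/\pi$.
\end{proof}

\begin{cor} \label{cor:nonreal}
Let $V\subseteq\bP^n$ be a subvariety of dimension $m\ge4$ such that $G|_V$ is nef. Put $\kappa=\frac14$ if $n\ge m_0$, and $\kappa=\frac1{16}$ otherwise. Then $\rho>\kappa m^2$. If some section of $G(-\ell(G))$ does not vanish identically on $V$, then also $\tau(G)\ge\kappa m^2$.
\end{cor}

\begin{proof}
We combine Lemmas \ref{lem:imaginary} and \ref{lem:angle}, with $k=\ell(G)$. In all cases $y>m/5$, and $5\pi<16$. This gives $\rho>m^2/16$ and, under the extra assumption, $16\tau(G)>m^2-1$. As $\tau(G)$ is an integer, $16\tau(G)\ge m^2$. If $n\ge m_0$, then $y\ge m$, and we get $\rho\ge m^2/\pi>m^2/4$ and $\tau(G)\ge(m^2-1)/\pi\ge m^2/4$ instead.
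\end{proof}

\section{Splitting and complete intersections} \label{sec:proofs}

We now put the two cases together. Let $m_0$ be the constant of Lemma \ref{lem:imaginary}.

\begin{proof}[Proof of Theorem \ref{thm:bundle}]
Suppose that $G$ does not split. Put $\kappa=\frac14$ if $n\ge m_0$ or $\Delta(G)\ge0$, and $\kappa=\frac1{16}$ otherwise. Apply Corollary \ref{cor:real} or Corollary \ref{cor:nonreal}, according to the sign of $\Delta(G)$, with $V=\bP^n$. Both Chern roots of $G$ then have real part greater than $\kappa n^2$. They are real or complex conjugate, so $c_1(G)>2\kappa n^2$ and $c_2(G)>\kappa^2n^4$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:large}]
Suppose that $X$ is not a complete intersection. Let $d=\deg X$, and let $s$ be the least degree of a hypersurface containing $X$. Take $E$ and $v=q+m+3$ as in Section \ref{sec:serre}, and put $G=E(-1)$. Then $G$ does not split, $G|_X$ is nef, and $\Delta(G)=v^2-4d$. Put $\kappa=\frac14$ if $m\ge m_0$ or $v^2\ge4d$, and $\kappa=\frac1{16}$ otherwise. We must show that
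\begin{equation} \label{eq:goal}
s>\kappa m^2,\qquad d>\kappa^2m^4,\qquad q+m+1>2\kappa m^2.
\end{equation}

Line bundles on $\bP^{m+2}$ have no $H^1$. So by \eqref{eq:serre}, the bundle $E(t-v)$ has a nonzero section if and only if $t\ge v$ or $t\ge s$. This means that
\[\tau(E)=\min\{s,v\},\qquad\tau(G)=\min\{s,v\}-1.\]

We claim that if $s<v$, then a nonzero section of $G(-\ell(G))=E(s-v)$ does not vanish identically on $X$. Indeed, by Lemma \ref{lem:section}(1) its zero scheme has pure codimension two and degree
\[P_E(v-s)=d-s(v-s)<d,\]
so it cannot contain $X$. We now distinguish two cases.

(1) Assume that $v^2\ge4d$. By Lemma \ref{lem:section}(2) we have $\ell(E)>v/2>0$. Hence $\tau(E)<v$, that is, $s<v$. By the claim, Corollary \ref{cor:real} applies to $G$ with $V=X$. So $s=\tau(G)+1>m^2/4$, and both Chern roots of $G$ are greater than $m^2/4$.

(2) Assume that $v^2<4d$. By Corollary \ref{cor:nonreal}, the Chern roots of $G$ have real part $\rho>\kappa m^2$. If $s\ge v$, then $s\ge2\rho+2>\kappa m^2$. If $s<v$, then the claim and Corollary \ref{cor:nonreal} give $s=\tau(G)+1>\kappa m^2$.

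In both cases $s>\kappa m^2$, and the Chern roots $\alpha,\beta$ of $G$ have real part greater than $\kappa m^2$. Therefore
\[d=(\alpha+1)(\beta+1)>\kappa^2m^4,\qquad q+m+1=\alpha+\beta>2\kappa m^2.\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{thebibliography}{EFG08}

\bibitem[BC83]{BC} E. Ballico and L. Chiantini, \emph{On smooth subcanonical varieties of codimension $2$ in $\bP^n$, $n\ge4$}, Ann. Mat. Pura Appl. \textbf{135} (1983), 99--117.

\bibitem[BV74]{BV} W. Barth and A. Van de Ven, \emph{A decomposability criterion for algebraic $2$-bundles on projective spaces}, Invent. Math. \textbf{25} (1974), 91--106.

\bibitem[BEL91]{BEL} A. Bertram, L. Ein and R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

\bibitem[EF02]{EF} Ph. Ellia and D. Franco, \emph{On codimension two subvarieties of $\bP^5$ and $\bP^6$}, J. Algebraic Geom. \textbf{11} (2002), 513--533.

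\bibitem[EFG08]{EFG} Ph. Ellia, D. Franco and L. Gruson, \emph{Smooth divisors of projective hypersurfaces}, Comment. Math. Helv. \textbf{83} (2008), 371--385.

\bibitem[Fed26]{Fed} T. Fedorov, \emph{On projective varieties of degree less than their dimension}, arXiv:2612.15357 (2026).

\bibitem[Har74]{Har74} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

\bibitem[Har78]{Har78} R. Hartshorne, \emph{Stable vector bundles of rank $2$ on $\bP^3$}, Math. Ann. \textbf{238} (1978), 229--280.

\bibitem[Hol89]{Hol} A. Holme, \emph{Codimension $2$ subvarieties of projective space}, Manuscripta Math. \textbf{65} (1989), 427--446.

\bibitem[HS85]{HS} A. Holme and M. Schneider, \emph{A computer aided approach to codimension $2$ subvarieties of $\bP_n$, $n\ge6$}, J. Reine Angew. Math. \textbf{357} (1985), 205--220.

\bibitem[Hor64]{Hor} G. Horrocks, \emph{Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. (3) \textbf{14} (1964), 689--713.

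\bibitem[Kle66]{Kle} S. Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. (2) \textbf{84} (1966), 293--344.

\bibitem[Lar73]{Lar} M. E. Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. \textbf{19} (1973), 251--260.

\bibitem[Mar80]{Mar} M. Maruyama, \emph{Boundedness of semi-stable sheaves of small ranks}, Nagoya Math. J. \textbf{78} (1980), 65--94.

\bibitem[Pol17]{Pol} P. Pollack, \emph{Bounds for the first several prime character nonresidues}, Proc. Amer. Math. Soc. \textbf{145} (2017), 2815--2826.

\bibitem[Sch66]{Sch} R. L. E. Schwarzenberger, Appendix One in F. Hirzebruch, \emph{Topological methods in algebraic geometry}, 3rd ed., Springer, 1966.

\end{thebibliography}

\end{document}
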